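\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\bigO{{\cal O}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\sech{{\rm sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Long time asymptotics for the KdV equation without fast decay: reflectionless limits, soliton resolution, and the Gurevich--Pitaevskii problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local shape, at large times, of KdV solutions to which classical inverse scattering does not apply. For every bounded solution, all limits of space-time translates are reflectionless on the absolutely continuous spectrum of multiplicity two of the initial Lax operator. This is an analogue for the KdV flow of Remling's theorem on shifts. It implies soliton resolution in the supremum norm for all data in $H^1(\R)$, with no weight and no smallness assumption. We also treat unbounded solutions with $u(x,0)\sim-(6x)^{1/3}$. At leading order and up to a phase, all of them have the algebraic and elliptic asymptotics known for the pole-free solution of the ${\rm P}_{\rm I}^2$ equation.
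\end{abstract}

\section{Introduction}
We consider real solutions of the KdV equation
\begin{equation}\label{KdV}
u_t+uu_x+\frac1{12}u_{xxx}=0
\end{equation}
for large $t$. One distinguished solution is the pole-free solution $y(x,t)$ of the second Painlev\'e I equation ${\rm P}_{\rm I}^2$, constructed in \cite{CV}. It grows like $-(6x)^{1/3}$ and describes the birth of a dispersive shock \cite{Du,CG}. Claeys \cite{C} proved that $y$ is asymptotically algebraic in one region of the $(x,t)$-plane, and that in another it is the modulated elliptic wave predicted by Gurevich and Pitaevskii \cite{GP} and Potemin \cite{Po}. He also described a train of solitons at one edge of the second region. At the end of his paper he asked whether other solutions of size $|x|^{1/3}$ behave in a similar way.

Constants, elliptic waves and solitons are all \emph{reflectionless} potentials. Such potentials are the usual outcome of a steepest descent analysis, but that method needs explicit or smooth spectral data. We prove that they appear for a more basic reason, and we answer the question of Claeys at leading order.

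\medskip

Let $L_t=\partial_x^2+2u(\cdot,t)$. For $\zeta$ in the upper half plane $\C_+$, let $\psi_\pm$ be the Weyl solutions of $L_t\psi=\zeta\psi$, those which are square integrable at $\pm\infty$. Put
\begin{equation}
m_\pm(x,t,\zeta)=\mp\frac{\partial_x\psi_\pm}{\psi_\pm},\qquad G(x,t,\zeta)=\frac1{m_++m_-}.
\end{equation}
Then $G$ is the diagonal of the kernel of $(\zeta-L_t)^{-1}$. We write $G^U(X,\zeta)$ for the same function built from a potential $U(X)$. The potential $U$ is reflectionless on a set $\Sigma\subset\R$ if, for each $X$, we have $\Re G^U(X,\lambda+i0)=0$ for almost every $\lambda\in\Sigma$. We take
\[
\Sigma=\{\lambda\in\R:\ m_+(0,0,\cdot)\mbox{ and }m_-(0,0,\cdot)\mbox{ have nontangential limits in }\C_+\mbox{ at }\lambda\}.
\]
This is the essential support of the absolutely continuous spectrum of multiplicity two of $L_0$. By a \emph{bounded solution} we mean a bounded function on $\R\times[0,\infty)$ which is a smooth solution of (\ref{KdV}) or a locally uniform limit of smooth solutions.

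\begin{theorem}{\bf (Reflectionless limits)}\label{thm:refl}
Let $u$ be a bounded solution, and let $t_n\geq0$ and $|x_n|+t_n\to\infty$. If $u(x_n+\cdot,t_n)\to U$ in the weak-$*$ topology of $L^\infty(\R)$, then $U$ is reflectionless on $\Sigma$.
\end{theorem}

Nothing is assumed about the behavior of $u$ as $x\to\pm\infty$, the geometry of $\Sigma$, or the singular spectrum. For $t_n=0$ the statement is contained in Remling's theorem \cite{R1}, which builds on \cite{BP}. For the KdV flow, Remling \cite{R2} proved that the modulus of the reflection coefficient cannot increase in the limit. Theorem \ref{thm:refl} says that it drops to zero on $\Sigma$. For instance, if the spectrum of $L_0$ is a finite union of intervals and agrees with $\Sigma$ up to a null set, then every limit $U$ is a finite-gap potential with that spectrum.

\medskip

Data in $H^1(\R)$ generate bounded solutions, by \cite{KPV} and the conservation laws. In this case $L_0$ has essential spectrum $(-\infty,0]$ and simple positive eigenvalues $\kappa_1^2>\kappa_2^2>\cdots$, possibly infinitely many.

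\begin{theorem}{\bf (Soliton resolution)}\label{thm:sol}
Let $u(\cdot,0)\in H^1(\R)$. There are functions $x_j(t)$ with $x_j(t)/t\to\kappa_j^2/3$ such that, for every integer $J\geq0$ not exceeding the number of positive eigenvalues,
\begin{equation}\label{resolution}
\limsup_{t\to+\infty}\ \sup_{x\in\R}\Big|u(x,t)-\sum_{j=1}^J\kappa_j^2\,\sech^2\big(\kappa_j(x-x_j(t))\big)\Big|\leq\kappa_{J+1}^2 .
\end{equation}
Here $\kappa_{J+1}=0$ if there are exactly $J$ positive eigenvalues. In particular $u(\cdot,t)\to0$ uniformly if there are none.
\end{theorem}

Soliton resolution is classical for data in weighted spaces \cite{ES,GT}. In $H^1$ it is known for data close to a sum of solitons, in regions $x>ct$ with $c>0$ \cite{MMT}. We are not aware of an earlier result for all data in an unweighted Sobolev space. Such data need not have Jost solutions, and $L_0$ may have embedded singular spectrum.

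\medskip

We now return to unbounded solutions. A \emph{cube root solution} is a smooth real solution of (\ref{KdV}) on $\R^2$ such that
\begin{equation}\label{class}
\partial_x^ju=\bigO(|x|^{1/3-j})\ \ (j\geq0),\qquad u_0(x):=u(x,0)=-(6x)^{1/3}(1+o(1)),
\end{equation}
as $x\to\pm\infty$, the first bound being uniform for bounded $t$. For the global existence theory in such classes see \cite{Me,BS}, and \cite{KKZ} for recent work. Let $s_-=-2\sqrt3$ and $s_+=\frac{2\sqrt{15}}{27}$.

\begin{theorem}{\bf (Algebraic region)}\label{thm:alg}
Let $u$ be a cube root solution. Let $\epsilon t_n\to+\infty$, with $\epsilon=\pm1$, and let $x_n|t_n|^{-3/2}\to s\in\R$. If $\epsilon=1$, suppose that $s\notin(s_-,s_+]$. Let $z_0$ be the smallest real root of
\begin{equation}\label{cubic}
z_0^3=24\epsilon z_0-48s .
\end{equation}
Then $u(x_n,t_n)=\big(\frac{z_0}2+o(1)\big)|t_n|^{1/2}$.
\end{theorem}

For $s_-<s<s_+$, the modulation equations
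\begin{align}
&\Big(\sum_j\beta_j\Big)^2+2\sum_j\beta_j^2=120,\qquad \Big(\sum_j\beta_j\Big)^3-4\sum_j\beta_j^3=360s,\label{mod1}\\
&\int_{\beta_3}^{\beta_2}(\lambda-\alpha)\sqrt{\Pi(\lambda)}\,d\lambda=0,\qquad \Pi(z)=\prod_{j=1}^3(z-\beta_j),\quad\alpha=-\frac12\sum_j\beta_j,\label{mod2}
\end{align}
have a solution with $\beta_3<\alpha<\beta_2<\beta_1$, see \cite{Po,C}. For $s=s_+$ we take $\beta_1=\beta_2=\sqrt{15}$ and $\beta_3=-\frac43\sqrt{15}$. The corresponding cnoidal wave is
\begin{equation}
W(X)=\frac{\beta_1-\beta_2+\beta_3}2+(\beta_2-\beta_3)\,{\rm cn}^2\big(\sqrt{\beta_1-\beta_3}\,X;\sigma\big),\qquad\sigma^2=\frac{\beta_2-\beta_3}{\beta_1-\beta_3}.
\end{equation}
When $\beta_1=\beta_2$ this is a soliton on the background $\beta_3/2$.

\begin{theorem}{\bf (Elliptic region)}\label{thm:ell}
Let $u$ be a cube root solution, let $t_n\to+\infty$, and let $x_nt_n^{-3/2}\to s\in(s_-,s_+]$. There are real numbers $X_n$ such that
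\begin{equation}
t_n^{-1/2}\,u\big(x_n+t_n^{-1/4}X,t_n\big)-W(X-X_n)\to0,
\end{equation}
uniformly for $X$ in compact sets.
\end{theorem}

\begin{remark}
Theorems \ref{thm:alg} and \ref{thm:ell} together cover every real $s$, including the two edges. For the single solution $y$ and $s\neq s_\pm$, more precise expansions are proved in \cite{C}. Dubrovin and Minakov \cite{DM} gave a Riemann--Hilbert description of compactly supported perturbations of $y$. We obtain no error rates and no formula for $X_n$. The phase cannot be the same for the whole class, which is invariant under translations in $x$. We do not address the other half of the question in \cite{C}, the reconstruction of $u$ from Stokes data.
\end{remark}

\subsection{Lax pair and Weyl solutions}
We write $\eta=\Im\zeta$ and $\omega=|\zeta|/|\eta|$. A dot denotes $\partial_\zeta$. Powers are principal branches, and values on $\R$ are limits from above. We use the following standard facts, see \cite{Te,R1}.
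\begin{itemize}
\item[(a)] $m_\pm$ and $-G$ are Herglotz functions of $\zeta$, that is, they map $\C_+$ analytically into $\C_+$. Moreover
\begin{equation}\label{ids}
G_x=1-2m_+G,\qquad 2GG_{xx}-G_x^2-4(\zeta-2u)G^2=-1 .
\end{equation}
\item[(b)] If $|U_n|\leq C$ on intervals exhausting $\R$, and $U_n\to U$ weakly on bounded intervals, then the functions $m_\pm$ converge locally uniformly on $\R\times\C_+$. For $|U|\leq C$ the values $m_\pm(X,i)$ stay in a compact subset of $\C_+$.
\item[(c)] A Herglotz function satisfies $|\dot f|\leq|f|/\eta$. Hence $|f(\zeta)|\leq2\omega|f(i|\zeta|)|$ and $|f(iR)|\leq\max(R/R',R'/R)\,|f(iR')|$.
\end{itemize}

Equation (\ref{KdV}) is the compatibility condition of $\Psi_x={\cal U}\Psi$, $\Psi_t={\cal V}\Psi$, where $\Psi=(\psi,\psi_x)^{\top}$ and
\begin{equation}\label{Lax}
{\cal U}=\begin{pmatrix}0&1\\ \zeta-2u&0\end{pmatrix},\qquad
{\cal V}=\frac16\begin{pmatrix}u_x&-2(\zeta+u)\\ u_{xx}-2(\zeta+u)(\zeta-2u)&-u_x\end{pmatrix}.
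\end{equation}
Let $T(x,t,\zeta)$ be the matrix solution with $T(0,0,\zeta)=I$. It is entire in $\zeta$, real for real $\zeta$, and has determinant $1$. The next lemma is known in various forms, see for example \cite{Ry}.

\begin{lemma}\label{lem:transport}
For bounded solutions and for cube root solutions, a solution of the Lax system which is a Weyl solution at $t=0$ is one for all $t$. For bounded solutions, $\|T\|\leq Ce^{C(|x|+t)}$ locally uniformly in $\zeta$.
\end{lemma}
\begin{proof}
Let $u$ be bounded, and let $\chi\geq0$ be a bump function of integral $1$ with small support around $x$. The pair $(\int\chi\psi,\int\chi\psi_x)$ is obtained from $\Psi(x,t)$ by a matrix close to $I$. For any test function $\varphi$,
\[
\frac d{dt}\int\varphi\psi=-\frac13\int(\zeta+u)\varphi\psi_x-\frac16\int u\,(\varphi\psi)_x .
\]
So the pair solves a linear ODE in $t$ whose coefficients are bounded in terms of $\sup|u|$, and are continuous under locally uniform convergence of $u$. This defines $T$ for limits of smooth solutions. It also gives $|\Psi(x,t)|\leq Ce^{Ct}|\Psi(x,0)|$ uniformly in $x$, and both claims follow.

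For a cube root solution, the Weyl solutions at $t=0$ are $\bigO(e^{-c|x|^{5/6}})$ at the relevant end, by (\ref{LG}) below. Along the curves $dx/dt=u/3$, the vector $\Psi$ evolves with the matrix ${\cal V}+\frac u3{\cal U}=\bigO(|x|^{1/3})$. In bounded time these curves move by $\bigO(|x|^{1/3})$, so the decay persists.
\end{proof}

From now on $\psi_\pm$ solve both equations of the Lax system. Their Wronskian $\psi_+\psi_-/G$ is then independent of $x$ and $t$. It follows that
\begin{equation}\label{M}
M:=G\begin{pmatrix}1&\frac12(m_--m_+)\\ \frac12(m_--m_+)&-m_+m_-\end{pmatrix}=T\,M^0\,T^{\top},
\end{equation}
where the superscript $0$ denotes the value at $x=t=0$. The functions $-M_{11}$ and $-M_{22}$ are Herglotz, and the spectrum of $L_t$ is the support of the sum of their measures. By (\ref{M}), the spectrum does not depend on $t$.

The next estimate uses a hyperbolic distance, in the spirit of \cite{KS}. It holds for $m_-$ after reflection.

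\begin{lemma}\label{lem:ric}
Let $v=\bigO(1+|x|)$ be a real potential with $m=m_+$. Put $k=\zeta^{1/2}=k_1+ik_2$ and $p=m-k$. Then
\begin{align}
&\frac{|p(x)|^2}{\Im m(x)}\leq\frac4\eta\int_x^\infty e^{-2k_1(x'-x)}v(x')^2dx',\label{rica}\\
&\int e^{-|x|/\ell}|p|^2dx\leq\frac{C\omega^2}{|\zeta|}\int e^{-|x|/\ell}v^2dx,\qquad\mbox{for }\ell\geq1/k_1.\label{ricb}
\end{align}
\end{lemma}
\begin{proof}
By truncation and Fatou's lemma we may assume that $v=p=0$ for large $x$. The Riccati equation reads
\begin{equation}\label{ric}
p'=p(m+k)+2v .
\end{equation}
With $q=|p|/\Im m$ and $D=|p|q$ it gives
\[
D'=2k_1D+\eta q^2+\frac{4v\,\Re p}{\Im m}\geq2k_1D+\eta q^2-4|v|q\geq 2k_1D-\frac{4v^2}\eta .
\]
This proves (\ref{rica}). Integrating the first inequality against $\chi=e^{-|x|/\ell}$, we find
\[
\int\chi\Big(k_1D+\frac\eta2q^2\Big)\leq\frac8\eta\int\chi v^2 .
\]
Next let $\vartheta=\arg(m+k)\in(0,\pi)$. Then $\vartheta'=\Im m-k_2+2v\,\Im(m+k)^{-1}$, so that
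\[
|p|^2\leq(D\vartheta)'+\frac{4\pi v^2}\eta+k_2D+2|v|q\Big(1+\frac{2|k|}{k_2}\Big).
\]
Integrate against $\chi$ and use $|k|/k_1\leq2\omega$ and $|k|/k_2\leq2\omega$. This gives (\ref{ricb}).
\end{proof}

Finally we recall the classical way to recognize a cnoidal wave. Here $\Pi^{1/2}=\prod_j(z-\beta_j)^{1/2}$.

\begin{lemma}\label{lem:cn}
Let $U\in L^\infty(\R)$ and $\beta_1\geq\beta_2>\beta_3$. Suppose that $G^U(X,z)=\frac12(z-\mu(X))\Pi(z)^{-1/2}$ for all $X$, with $\mu$ real. Then $U=\frac12\sum\beta_j-\mu$. Moreover $U$ is a translate of $W$, or else $\beta_1=\beta_2$ and $U=\beta_3/2$.
\end{lemma}
\begin{proof}
The Herglotz property forces $\beta_3\leq\mu\leq\beta_2$. By (\ref{ids}),
\[
2(z-\mu)\mu''+\mu'^2+4(z-2U)(z-\mu)^2=4\Pi(z).
\]
The coefficient of $z^2$ gives the formula for $U$. Expanding at $z=\mu$ gives $\mu'^2=4\Pi(\mu)$ and $\mu''=2\Pi'(\mu)$. Hence $\mu=\beta_3+(\beta_2-\beta_3)\,{\rm sn}^2(\sqrt{\beta_1-\beta_3}\,(X-X_0);\sigma)$, or $\mu=\beta_2=\beta_1$.
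\end{proof}

\subsubsection*{Outline}
In both settings, the boundary values of $\psi_\pm$ on the spectrum satisfy a relation that does not depend on $(x,t)$, while they oscillate faster and faster in the spectral variable. Averaging over these oscillations makes $G$ purely imaginary. Section \ref{sec:bdd} carries this out for bounded solutions, whose spectral data are only measurable. Theorem \ref{thm:sol} is deduced in Section \ref{sec:sol}. For cube root solutions the spectrum is simple and the amplitude grows. We prove a priori estimates for them in Section \ref{sec:est} and locate the bands in Section \ref{sec:reg}. Section \ref{sec:gen} lists open questions.

\section{Bounded solutions}\label{sec:bdd}
Since $x_n$ can be replaced by $x_n+X$, Theorem \ref{thm:refl} follows once we show that
\begin{equation}\label{goal}
\arg G^U(0,\lambda+i0)=-\frac\pi2\qquad\mbox{for almost every }\lambda\in\Sigma .
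\end{equation}
Put $P_n=(x_n,t_n)$ and $\ell_n=|x_n|+t_n$. We may assume that $P_n/\ell_n\to(\bar x,\bar t)\neq(0,0)$. Let $\gamma_n$ be the path of length $\ell_n$ from $(0,0)$ through $(0,t_n)$ to $P_n$. We normalize $\Psi_\pm^0=(1,\mp m_\pm^0)^\top$. Fix a bounded measurable set $\Lambda\subset\Sigma$ on which $m_\pm^0(\lambda)$ lie in a compact subset of $\C_+$. Countably many such sets exhaust $\Sigma$.

The matrices $\dot{\cal U}$ and $\dot{\cal V}$ contain no derivatives of $u$. For this reason the integral identities below pass from smooth solutions to their limits.

\subsection{Upper bounds for the transfer matrix}
This step follows Last and Simon \cite{LS} and Avila, Last and Simon \cite{ALS}. For real $A,B$ and $\lambda\in\Lambda$,
\begin{equation}\label{posdef}
-\Im\big[(A,B)M^0(A,B)^\top\big]=|G^0|^2\big(\Im m_-^0\,|A-m_+^0B|^2+\Im m_+^0\,|A+m_-^0B|^2\big)\geq c(A^2+B^2).
\end{equation}
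By (\ref{M}), $\|T(P,\lambda)\|^2\leq-C\,\Im(M_{11}+M_{22})(P,\lambda)$. The Herglotz representation and fact (b) then give $\int_\Lambda\|T(P,\lambda)\|^2d\lambda\leq C$ for all points $P$. Hence, for $\delta>0$,
\begin{equation}\label{good1}
\|T(P_n,\lambda)\|^2+\frac1{\ell_n}\int_{\gamma_n}\|T(P,\lambda)\|^2\,|dP|\leq\frac1\delta
\end{equation}
for all $\lambda\in\Lambda$ outside a set of measure at most $C\delta$.

Along $\gamma_n$, the matrix $T(P,\lambda)^{-1}T(P,\zeta)$ solves a linear ODE. For $|\zeta-\lambda|\leq1$ its coefficient has norm at most $C|\zeta-\lambda|\,\|T(P,\lambda)\|^2$. By Gronwall's inequality, (\ref{good1}) implies
\begin{equation}\label{exptype}
\|T(P_n,\lambda+\xi/\ell_n)\|\leq\delta^{-1/2}e^{C|\xi|/\delta},\qquad\xi\in\C,\ |\xi|\leq\ell_n .
\end{equation}

\subsection{A lower bound for the speed of oscillation}
For the shift, monotonicity in $\lambda$ forces the transfer matrix to rotate quickly. The time evolution has no such monotonicity, and we use Jensen's inequality instead. Define
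\begin{equation}\label{Gamma}
\Gamma_n(\zeta)=\frac{G^0}{\ell_n}\det\big(\dot T(P_n,\zeta)\Psi_+^0,\ T(P_n,\zeta)\Psi_-^0\big).
\end{equation}
Since ${\cal U}$ and ${\cal V}$ are traceless, the derivatives of this determinant with respect to the endpoint are $\det(\dot{\cal U}\Psi_+,\Psi_-)$ and $\det(\dot{\cal V}\Psi_+,\Psi_-)$. Therefore
\begin{equation}
\Gamma_n=\frac1{3\ell_n}\int_0^{t_n}\big((2\zeta-u)M_{11}-M_{22}\big)(0,t)\,dt-\frac1{\ell_n}\int_0^{x_n}M_{11}(x,t_n)\,dx .
\end{equation}
As $u$ is bounded, $\Gamma_n=f_1-f_2-\zeta f_3$, where the $f_j$ are Herglotz functions (or zero) with $|f_j(i)|\leq C$. Transplanted to the disk, such functions and $\zeta$ itself are bounded in the Hardy space $H^{1/2}$. So $\Gamma_n$ is bounded in $H^{1/4}$.

For large $\zeta=i\eta$, (\ref{rica}) gives $m_\pm=\zeta^{1/2}(1+\bigO(1/\eta))$ uniformly in $P$. Thus
\[
\Gamma_n(\zeta)=\frac{t_n}{2\ell_n}\zeta^{1/2}\big(1+\bigO(1/\eta)\big)-\frac{x_n}{2\ell_n}\zeta^{-1/2}\big(1+\bigO(1/\eta)\big).
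\]
Because $(\bar x,\bar t)\neq(0,0)$, there is a point $\zeta_0=i\eta_0$ with $\liminf|\Gamma_n(\zeta_0)|>0$. Now $\log|\Gamma_n(\zeta_0)|$ is at most the Poisson integral of $\log|\Gamma_n|$, and the positive part of that integral is bounded. So the negative part is bounded too. For large $n$ we conclude that
\begin{equation}\label{good2}
|\Gamma_n(\lambda)|\geq\delta
\end{equation}
for all $\lambda\in\Lambda$ outside a set of measure at most $C/\log(1/\delta)$.

Let $\Lambda_n$ be the set of $\lambda\in\Lambda$ satisfying (\ref{good1}) and (\ref{good2}). Then $\limsup_n|\Lambda\setminus\Lambda_n|\to0$ as $\delta\to0$.

\subsection{Scaling limits in the spectral variable}
Fix $\delta$ and $\lambda\in\Lambda$. Let ${\cal F}$ be the set of limits of the functions $\xi\mapsto T(P_n,\lambda+\xi/\ell_n)$ along subsequences on which $\lambda\in\Lambda_n$. By (\ref{exptype}), ${\cal F}$ is a compact set of real entire unimodular matrices of exponential type. By (\ref{Gamma}) and (\ref{good2}), none of them is constant. We classify them by a Liouville argument, an idea used by Lubinsky \cite{Lu} for Christoffel--Darboux kernels.

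In this subsection $m_\pm^0$ and $G^0$ denote the boundary values at $\lambda$. For an element of ${\cal F}$ with first row $(A,B)$, put
\[
f_\pm=A\mp m_\pm^0B,\qquad G_\infty=G^0f_+f_- .
\]
For $\xi\in\C_+$, the value $G_\infty(\xi)$ is the limit of $G(P_n,\lambda+\xi/\ell_n)$, since the approach to $\lambda$ is nontangential.

\begin{proposition}\label{prop:liouville}
There is $\tau_0>0$, depending on $\lambda$ and $\delta$, such that every element of ${\cal F}$ satisfies
\[
G_\infty(\xi)=-ic_0\big(1+c_1e^{2i\tau\xi}\big),\qquad\mbox{with }c_0>0,\quad|c_1|\leq1,\quad\tau\geq\tau_0 .
\]
\end{proposition}
\begin{proof}
We first show that $(A,B)$ is not constant. If it were, the second row would be a constant plus $c(\xi)(A,B)$, with $c$ real entire. The limits of $m_\pm(P_n,\lambda+\xi/\ell_n)$ would then be constants $\mp c(\xi)$. Both have nonnegative imaginary part in $\C_+$, so $\Im c$ is bounded there, and by symmetry in $\C$. Thus $c$ and the whole matrix are constant, which is excluded.

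Since $\Im G_\infty\leq0$ in $\C_+$, we have $\int|\Im G_\infty|(1+\xi^2)^{-1}d\xi<\infty$. By (\ref{posdef}),
\begin{equation}\label{poisson}
\int_\R\frac{A^2+B^2}{1+\xi^2}\,d\xi<\infty .
\end{equation}
So $f_+$ and $f_-$ are nonzero functions of Cartwright class \cite{Le}. On this class the mean type $h(f)=\limsup_{\eta\to+\infty}\eta^{-1}\log|f(i\eta)|$ is additive, and $h(G_\infty)=0$. Hence $h(f_+)+h(f_-)=0$.

Suppose that $h(f_+)=-\tau\leq0$; the other case is symmetric. The functions $A$ and $B$ are combinations of $f_+$ and $f_-$, so they have mean type at most $\tau$ in $\C_+$. Being real, they have the same property in the lower half plane. Therefore $f=e^{-i\tau\xi}f_+$ has nonpositive mean type in both half planes, and so has exponential type zero. By (\ref{poisson}), $(f(\xi)-f(0))/\xi$ is in $L^2(\R)$, and it vanishes by the Paley--Wiener theorem. We have shown that
\[
f_+(\xi)=ce^{i\tau\xi},\qquad c\neq0 .
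\]
For real $\xi$, the definition of $f_\pm$ gives $G^0f_-=(2i\,\Im m_+^0)^{-1}\bar f_++c'f_+$ with a constant $c'$. Multiplying by $f_+$ yields the formula for $G_\infty$, and $|c_1|\leq1$ if $\tau>0$ because $\Im G_\infty\leq0$.

It remains to bound $\tau$ from below. Otherwise, by compactness, some element of ${\cal F}$ would have $f_+$ or $f_-$ constant. As $m_\pm^0$ are not real, $(A,B)$ would be constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:refl}}
The functions $\arg G(P_n,\cdot)$ are harmonic with values in $(-\pi,0)$, and converge to $\arg G^U(0,\cdot)$ by fact (b). Their boundary values therefore converge in the weak-$*$ sense. For fixed $\eta>0$, the Poisson integral of $1_\Lambda$ at height $\eta/\ell_n$ converges to $1_\Lambda$ in $L^1$. Hence
\[
\int_\Lambda\Big(\arg G^U(0,\lambda+i0)+\frac\pi2\Big)d\lambda=\lim_{n\to\infty}\int_\Lambda\Big(\arg G(P_n,\lambda+i\eta/\ell_n)+\frac\pi2\Big)d\lambda .
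\]
By Fatou's lemma, the modulus of the right hand side is at most
\[
\frac\pi2\limsup_n|\Lambda\setminus\Lambda_n|+\int_\Lambda\limsup_n\,1_{\Lambda_n}(\lambda)\Big|\arg G(P_n,\lambda+i\eta/\ell_n)+\frac\pi2\Big|\,d\lambda .
\]
By Proposition \ref{prop:liouville}, the last integrand is at most $\frac\pi2e^{-2\tau_0\eta}$. Letting $\eta\to\infty$ and then $\delta\to0$, we see that the left hand side vanishes. The same holds for every measurable subset of $\Lambda$, which proves (\ref{goal}). \qed

\section{Soliton resolution}\label{sec:sol}
Let $u(\cdot,0)\in H^1(\R)$, so that $u(\cdot,t)$ is bounded in $H^1$. Deift and Killip \cite{DK} proved that for a square integrable potential on a half line, the absolutely continuous spectrum is essentially supported on the whole essential spectrum. Applied to both half lines, this gives $\Sigma=(-\infty,0)$ up to a null set.

\subsection{Location of the eigenfunctions}
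Let $e_j(\cdot,t)$ be the normalized eigenfunction of $L_t$ for $\kappa_j^2$. The residue of $G$ at $\kappa_j^2$ is $e_j^2$. Taking residues in (\ref{M}) shows that $e_j$, with a suitable sign, solves the Lax system. We have $\kappa_j^2\leq2\int ue_j^2\leq2\|u\|_2\|e_j\|_\infty$. Let $x_j(t)$ be a point where $|e_j(\cdot,t)|$ is maximal. Then
\begin{equation}\label{ejlow}
|e_j(x_j(t),t)|\geq c_j>0 .
\end{equation}

\begin{lemma}\label{lem:speed}
As $t\to+\infty$, we have $x_j(t)/t\to\kappa_j^2/3$.
\end{lemma}
\begin{proof}
Fix a nonreal $\zeta$ and let $\ell=|x|+t\geq1$. By (\ref{ricb}), the functions $m_\pm-\zeta^{1/2}$ are bounded in $L^2(dx)$, uniformly in $t$. Furthermore
\begin{equation}\label{logder}
\partial_x\log\psi_\pm=\mp m_\pm,\qquad\partial_t\log\psi_\pm=\pm\frac13(\zeta+u)m_\pm+\frac16u_x .
\end{equation}
Integrate along the path from $(0,0)$ through $(x',0)$ and $(x',t)$ to $(x,t)$, and average over $x'$ with a smooth weight on the scale $\ell$. By the Cauchy--Schwarz inequality,
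\begin{equation}\label{free}
\log\psi_\pm(x,t,\zeta)=\mp\Big(x\zeta^{1/2}-\frac t3\zeta^{3/2}\Big)+\bigO(\ell^{1/2}).
\end{equation}

Normalize $\psi_\pm$ to be analytic near $\zeta=\kappa_j^2$ and equal there to nonzero multiples of $e_j$. Take $t_n\to\infty$ such that $P_n=(x_j(t_n),t_n)$ satisfies $P_n/\ell_n\to(\bar x,\bar t)$. The functions $\ell_n^{-1}\log|\psi_\pm(P_n,\cdot)|$ are subharmonic near $\kappa_j^2$, and bounded above by Lemma \ref{lem:transport}. Apply the mean value inequality on a small circle around $\kappa_j^2$. By (\ref{ejlow}), (\ref{free}) and Fatou's lemma, we get $0\leq\mp(\bar x\kappa_j-\bar t\kappa_j^3/3)$ for both signs. Hence $\bar x=\bar t\kappa_j^2/3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sol}}
Let $t_n\to+\infty$ and let $a_n\in\R$ be arbitrary. Along a subsequence, $u(a_n+\cdot,t_n)$ converges locally uniformly to some $U\in H^1$, and each $x_j(t_n)-a_n$ has a limit in $[-\infty,\infty]$. By Lemma \ref{lem:speed}, at most one of these limits is finite.

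By fact (b), $G^U(X,\cdot)$ is analytic off the spectrum of $L_0$, and its residue at $\kappa_j^2$ is $\lim e_j(a_n+X,t_n)^2$. If this limit is not identically zero, it is the square of a normalized eigenfunction. Then no mass of $e_j(a_n+\cdot,t_n)^2$ escapes to infinity. Since $e_j$ is bounded in $H^1$, (\ref{ejlow}) shows that $x_j(t_n)-a_n$ stays bounded. Conversely, if $x_j(t_n)-a_n$ stays bounded, the residue is not identically zero.

Thus $G^U(X,\cdot)$ has at most one positive pole $\kappa_j^2$. Elsewhere on $(0,\infty)$ it is real and decreasing, and it is positive near $+\infty$. By Theorem \ref{thm:refl}, its argument is $-\pi/2$ almost everywhere on $(-\infty,0)$. The boundary values of the argument determine a Herglotz function up to a positive factor, which is fixed by $G^U\sim\frac12\zeta^{-1/2}$. So
\[
G^U(X,\zeta)=\frac1{2\zeta^{1/2}}\qquad\mbox{or}\qquad G^U(X,\zeta)=\frac{\zeta-\mu(X)}{2\zeta^{1/2}(\zeta-\kappa_j^2)} .
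\]
In the first case $U=0$ by (\ref{ids}). In the second case, Lemma \ref{lem:cn} gives $U=\kappa_j^2\,\sech^2(\kappa_j(X-X_0))$. The eigenfunction of this potential has its only maximum at $X_0$, so $x_j(t_n)-a_n\to X_0$.

Consequently the difference in (\ref{resolution}), evaluated at $(a_n,t_n)$, tends to $0$ if $U=0$ or $j\leq J$. Otherwise it tends to $U(0)\in[0,\kappa_{J+1}^2]$. The sequence was arbitrary, so (\ref{resolution}) follows. \qed

\section{Estimates for unbounded solutions}\label{sec:est}
In this section and the next, $u$ is a cube root solution. We fix $s_0>0$ and consider points $(x,t)$ with
\[
\rho:=|t|^{1/2}\ \mbox{ large},\qquad|x|\leq s_0\rho^3 .
\]
Constants may depend on $u$ and $s_0$. We need two facts about functions with polynomial growth at the real axis.
\begin{itemize}
\item[(d)] A subharmonic function on $r/2<|\zeta|<2r$ which is at most $\omega^N$ is at most $C_N$ on $|\zeta|=r$, see \cite{Do}.
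\item[(e)] An analytic function bounded by $\eta^{-N}$ above an interval has a boundary value which is a distribution of order $N+1$, with uniform bounds. Under such a bound, convergence in $\C_+$ implies convergence of the boundary values \cite[Section 3.1]{H1}.
\end{itemize}

\subsection{The Weyl solution off the real axis}
\begin{lemma}\label{lem:L2}
For $\ell\geq1$ and $|t'|\leq\ell^{2/3}$, we have $\int e^{-|x|/\ell}u(x,t')^2dx\leq C\ell^{5/3}$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty$ equal $1$ near $0$. Put $B=(1-\chi(x/\ell))u_0$ and $b=B-t'BB'$. Then $\partial_x^jb=\bigO((\ell+|x|)^{1/3-j})$. Substituting $b$ into (\ref{KdV}) leaves the residual
\[
-t'(B^2B')'+t'^2BB'(BB')'+\tfrac1{12}b_{xxx}=\bigO\big(\ell^{2/3}/(\ell+|x|)\big).
\]
By (\ref{class}) and Taylor's formula in $t'$, the difference $v=u-b$ and its derivatives are $\bigO(1/|x|)$ at infinity. We may therefore integrate by parts, and obtain
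\[
\Big|\frac d{dt'}\|v\|_2^2\Big|\leq C\ell^{-2/3}\|v\|_2^2+C\ell^{1/6}\|v\|_2 .
\]
The bound $\|v\|_2\leq C\ell^{5/6}$ holds at $t'=0$, and so it holds for $|t'|\leq\ell^{2/3}$.
\end{proof}

Given $K\geq1$ and a large $R$, put $a=(KR)^3$ and normalize
\begin{equation}\label{norm}
\psi_+(a,0,\zeta)=1,\qquad\psi_+\psi_-=G .
\end{equation}
On $[a,\infty)$ we have $2u_0<-3KR$. Hence $\psi_+(x,t,\cdot)$ is analytic for $|\zeta|<3KR$ and real on the real axis. Its zeros are poles of $m_+$, so they are real and simple.

\begin{proposition}\label{prop:log}
For $\zeta\in\C_+$ we have
\begin{align}
&\log\frac{\psi_+(x,t,\zeta)}{\psi_+(0,0,\zeta)}=-x\zeta^{1/2}+\frac t3\zeta^{3/2}+\bigO\big(\omega^4(1+\rho^4|\zeta|^{-1/2})\big),&&|\zeta|\geq1,\label{log1}\\
&\log\psi_+(0,0,\zeta)=\int_0^a(\zeta-2u_0)^{1/2}dx'+\bigO_K(R^6\eta^{-4}),&&|\zeta|\leq2KR.\label{log2}
\end{align}
\end{proposition}
\begin{proof}
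Let $k=\zeta^{1/2}$ and $p=m_+-k$. Apply (\ref{ricb}) and Lemma \ref{lem:L2} with $\ell=\max(\rho^3,1/k_1)\leq2\omega\rho^3$. At all times between $0$ and $t$ we get
\[
\int_{|x'|\leq(s_0+1)\rho^3}\big(u^2+|\zeta||p|^2\big)dx'\leq C\omega^4\rho^5 .
\]
By (\ref{logder}) and (\ref{ric}),
\[
\partial_x\log\psi_+=-k-p,\qquad\partial_t\log\psi_+=\frac{k^3}3+\frac{up}3-\frac{kp^2}6+\frac16(kp+u)_x .
\]
Integrate along the paths used in Lemma \ref{lem:speed}, and average over $|x'|\leq\rho^3$ with a smooth weight. After an integration by parts, the last term contributes $\bigO(\omega^2)$. The other error terms contribute $\bigO(\omega^4\rho^4/|k|)$. This proves (\ref{log1}).

For (\ref{log2}), apply (\ref{rica}) at $x'\in[0,a]$ to the potential $u_0-u_0(x')$, with spectral parameter $\zeta-2u_0(x')$. Since $u_0$ is Lipschitz, the right hand side is at most $C\eta^{-1}k_1^{-3}\leq C_KR^{3/2}\eta^{-4}$. As $\Im m\leq|k|+|p|$, we obtain
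\[
m_+(x',0,\zeta)=(\zeta-2u_0(x'))^{1/2}+\bigO_K(R^3\eta^{-4}).
\]
Integration over $[0,a]$ finishes the proof.
\end{proof}

The last argument also applies at a fixed time $t$, and to $m_-$. With $F(\zeta)=2\zeta^{1/2}G(x,t,\zeta)$ it gives, for each fixed $(x,t)$,
\begin{equation}\label{trace}
\zeta\big(F(\zeta)-1\big)\to u(x,t),\qquad\mbox{as }\zeta=i\eta\to i\infty .
\end{equation}

\subsection{The conserved weight}
At $t=0$, let $k(x)=(\zeta-2u_0(x))^{1/2}$ with $\Im\zeta\geq0$, so that $\Re k\geq0$. On a half line where $k\neq0$, put
\[
{\cal E}(x)=\frac{|k'|}{|k|^2}+\Big|\int_{\pm\infty}^x\big|k^{-1/2}(k^{-1/2})''\big|\,dx'\Big| .
\]
If ${\cal E}$ is smaller than an absolute constant, the Liouville--Green theorem \cite[Chapter 6]{Ol} provides a solution on this half line, continuous in $\zeta$, with
\begin{equation}\label{LG}
\psi_\pm={\rm const}\cdot k^{-1/2}e^{\mp\int^xk}\big(1+\bigO({\cal E})\big),\qquad m_\pm=k\big(1+\bigO({\cal E})\big).
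\end{equation}
For bounded $\zeta$ we have ${\cal E}=\bigO(|x|^{-7/6})$. For $\zeta\in\C_+$, we have $\dot m_-(x_0)=\psi_-(x_0)^{-2}\int_{-\infty}^{x_0}\psi_-^2$, and an integration by parts turns this into
\begin{equation}\label{mdot}
\dot m_-(x_0)=\frac1{2k(x_0)}+\int_{-\infty}^{x_0}\Big(\frac{k'}{2k^2}+1-\frac{m_-}k\Big)\frac{\psi_-^2}{\psi_-(x_0)^2}\,dx .
\end{equation}
The integrand is $\bigO({\cal E}|k(x_0)/k|)$, which is integrable. So, for very negative $x_0$, the function $m_-(x_0,0,\cdot)$ is $C^1$ up to any given real interval, where $\Im m_->0$. Using $T$, we see that at every $(x,t)$ the functions $m_-$, $G$ and $\psi_-$ are $C^1$ up to the real axis.

For real $\lambda$ with $|\lambda|<3KR$, define
\[
w(\lambda)=|\psi_-|^2\,\Im m_->0 .
\]
This is a multiple of the Wronskian of $\psi_-$ and $\bar\psi_-$, so it does not depend on $(x,t)$. Since $\psi_+$ is real and the Wronskian of $\psi_+$ and $\psi_-$ is $1$,
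\begin{equation}\label{jump}
\Im\psi_-=-w\psi_+,\qquad\Im G=-w\psi_+^2 .
\end{equation}
Thus $w$ plays the role of a $\zeta$-dependent Stokes multiplier. Differentiating (\ref{jump}) gives
\begin{equation}\label{loop}
\Im\Big[G\,\frac{\dot\psi_+}{\psi_+}\Big]+\frac{\dot w}{2w}\,\Im G=\frac12\,\Im\dot G ,
\end{equation}
where $G\dot\psi_+/\psi_+=\psi_-\dot\psi_+$ is continuous up to $\R$. This is a local analogue of the ladder relations for orthogonal polynomials \cite{CI}.

By (\ref{class}) and interpolation, $u_0'\sim-2(6x)^{-2/3}$. So for large $|\lambda|$ there is a unique turning point $x_\lambda$ with $2u_0(x_\lambda)=\lambda$, and $|x_\lambda|\asymp|\lambda|^3$.

\begin{proposition}\label{prop:w}
With the normalization (\ref{norm}),
\begin{align}
&\log w(\lambda)=-2\int_{-\infty}^a\Re(\lambda-2u_0)^{1/2}dx+\bigO_K(\log R),&&|\lambda|\leq KR,\label{w1}\\
&\frac{\dot w}w(\lambda)=-\int_{x_\lambda}^a(\lambda-2u_0)^{-1/2}dx+\bigO_K(R^{4/3}),&&R/K\leq|\lambda|\leq KR.\label{w2}
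\end{align}
\end{proposition}
\begin{proof}
We work at $t=0$. Let $|\lambda|$ be large, let $d=|\lambda|^{2/3}$, and put $x_0=x_\lambda-C_0d$ and $x_1=x_\lambda+C_0d$. We have $|k|^2\asymp|x-x_\lambda|(|\lambda|^3+|x|)^{-2/3}$. On $(-\infty,x_0]$ and on $[x_1,\infty)$ it follows from (\ref{class}) that
\begin{equation}\label{Ebound}
{\cal E}(x)\leq\frac C{|k||x-x_\lambda|}+C|\lambda|^{-3/2}1_{|x|\leq|x_\lambda|},\qquad\mbox{and hence}\quad\int\frac{\cal E}{|k|}\,dx\leq Cd^2 .
\end{equation}
Fix $C_0$ so large that ${\cal E}$ is small on both half lines. On $[x_0,x_1]$ we have $|k|\leq C/d$, so the equation has bounded coefficients in the variable $x/d$. Therefore $|m_-|\asymp\Im m_-\asymp1/d$ and $|G|\leq Cd$ on this interval. Also $m_+(x_1)\asymp1/d$, so $|\Im G(x_1)|\asymp d$.

Now $w=|\Im G(x_1)|\,\psi_+(x_1)^{-2}$, and (\ref{LG}) gives (\ref{w1}). For bounded $\lambda$ the same argument works with a fixed large $x_1$, because $|\Im G(x_1)|$ is continuous and positive.

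For (\ref{w2}), let $\Omega$ be the Wronskian of $\dot\psi_+$ and $\psi_-$. Then $\Omega_x=-G$ and
\[
\Omega=\frac{\dot\psi_+}{\psi_+}+\dot m_+G=-\frac{\dot\psi_-}{\psi_-}-\dot m_-G .
\]
Use the first expression at $a$, where $\dot\psi_+=0$, and the second at $x_0$. From the definition of $w$ we get
\[
\frac{\dot w}w=-2\,\Re\int_{x_0}^aG\,dx-2\,\Re(\dot m_+G)(a)-2\,\Re(\dot m_-G)(x_0)+\frac{\Im\dot m_-}{\Im m_-}(x_0).
\]
On $[x_1,\infty)$, the equation $G_x=1-2m_+G$ and the bound at $x_1$ give $|G|\leq C/k$. We have $\dot m_+(a)=\int_a^\infty\psi_+^2\leq C/k(a)$, and $|\dot m_-(x_0)|\leq Cd$ by (\ref{mdot}) and (\ref{Ebound}). So the last three terms are $\bigO(d^2)$, as is the integral over $[x_0,x_1]$. On $[x_1,a]$ write
\[
G=\frac1{2k}-\frac{G_x}{2k}+\Big(1-\frac{m_+}k\Big)G .
\]
Integrating the middle term by parts and using (\ref{Ebound}), we find $\int_{x_1}^aG=\int_{x_\lambda}^a(2k)^{-1}+\bigO(d^2)$.
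\end{proof}

\subsection{A priori bounds}
The next result bounds $u$ pointwise. It also shows that, up to a small error, $u$ is determined by the values of $G$ on the scale $|\zeta|\asymp\rho$.

\begin{proposition}\label{prop:tail}
There are constants $A_0$ and $C$ such that, for large $\rho$, we have $|u(x,t)|\leq C\rho$ and
\begin{equation}\label{tail}
\big|\zeta(F(\zeta)-1)-u(x,t)\big|\leq C\Big(\frac{A^2\rho^2}\eta+\frac\rho{A^3}+1\Big),\qquad\zeta=i\eta,\quad\eta\geq4A\rho,\quad A\geq A_0 .
\end{equation}
\end{proposition}
\begin{proof}
We first show that the jump of $F$ is small in a weak sense. Take $K=4$ and any $R\geq A_0\rho$ in (\ref{norm}). By Proposition \ref{prop:log} and Cauchy's estimate, for $R/4\leq|\zeta|\leq4R$,
\[
\frac{\dot\psi_+}{\psi_+}=\frac12\int_0^a(\zeta-2u_0)^{-1/2}dx'-\frac x2\zeta^{-1/2}+\frac t2\zeta^{1/2}+r_1,\qquad|r_1|\leq C\omega^5(R+\rho^4R^{-3/2}).
\]
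Insert this and (\ref{w2}) into (\ref{loop}). For $R/2\leq|\lambda|\leq2R$ we obtain
\begin{equation}\label{Zeq}
Z\,\Im F=\Im\Big[\frac12\dot G-r_1G\Big]+\bigO(R^{4/3})\,\Im G,
\end{equation}
where
\[
Z(\lambda)=\frac1{4\lambda^{1/2}}\int_0^{x_\lambda}(\lambda-2u_0)^{-1/2}dx'-\frac x{4\lambda}+\frac t4 .
\]
For either sign of $\lambda$, the first term of $Z$ is real and negative, of size $R^2$. It dominates the other two if $A_0$ is large. Moreover $Z^{(j)}=\bigO(R^{2-j})$, as one sees from (\ref{class}) by using $\lambda-2u_0$ as the variable of integration near $x_\lambda$.

Let $\varphi$ be smooth and supported in $\frac12\leq|\lambda|\leq2$, and test (\ref{Zeq}) against $\varphi(\lambda/R)/Z$. By fact (c), $|G|\leq C\omega|G(iR)|$ and $|\dot G|\leq|G|/\eta$ on this scale, so fact (e) applies to the first term on the right. For the second we use $\int_{-2R}^{2R}|\Im G|\leq CR|G(iR)|$. The result is
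\begin{equation}\label{dyadic}
\Big|\int\varphi(\lambda/R)\,\Im F(\lambda)\,d\lambda\Big|\leq C\|\varphi\|_{C^7}\,|F(iR)|\,\big(R^{-1/6}+\rho^4R^{-3}\big).
\end{equation}

Now put $R_0=A\rho$, $\Delta=1+\rho A^{-3}$ and $F_*=\sup_{R\geq R_0}|F(iR)|$, which is finite by (\ref{trace}). Choose a real $\varphi$ with $\sum_{j\geq0}\varphi(2^{-j}\lambda)=1$ for $|\lambda|\geq1$, and set
\[
J(\zeta)=\frac1\pi\sum_{j\geq0}\int\varphi\Big(\frac\lambda{2^jR_0}\Big)\frac{\Im F(\lambda)}{\lambda-\zeta}\,d\lambda .
\]
By (\ref{dyadic}), the series converges and $|J|\leq C\omega^8F_*\Delta/|\zeta|$. By reflection, $F-J$ is analytic for $|\zeta|>R_0$. By facts (c) and (d), it is bounded by $CF_*$ for $|\zeta|\geq2R_0$. Its Laurent series therefore gives
\[
F-J=1+\frac{c}\zeta+\bigO\big(F_*R_0^2|\zeta|^{-2}\big),\qquad|c|\leq CF_*R_0,\qquad|\zeta|\geq4R_0 .
\]
Here the constant term is determined by (\ref{trace}), which also shows that $c=u(x,t)+\bigO(F_*\Delta)$.

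It remains to bound $F_*$. For $\eta\geq4R_0$ we have found that $|F(i\eta)-1|\leq CF_*R_0/\eta$. By fact (c), this implies $F_*\leq b^{1/2}(1+CF_*/b)$ for every $b\geq4$. Taking $b$ large gives $F_*\leq C$. This proves (\ref{tail}), and the choice $A=A_0$ gives $|u|\leq C\rho$.
\end{proof}

\section{Algebraic and elliptic regions}\label{sec:reg}
Let $(x_n,t_n)$, $s$ and $\epsilon$ be as in Theorem \ref{thm:alg} or Theorem \ref{thm:ell}, with $\epsilon=1$ in the latter. Write $\rho=|t_n|^{1/2}$ and $N=\rho^{7/2}$, and set
\[
U_n(X)=\rho^{-1}u(x_n+\rho^{-1/2}X,t_n),\qquad G_n(X,z)=G^{U_n}(X,z)=\rho^{1/2}G(x_n+\rho^{-1/2}X,t_n,\rho z).
\]
By Proposition \ref{prop:tail}, $|U_n|\leq C$ on intervals exhausting $\R$. Pass to any subsequence along which $U_n$ has a weak limit $U$. By fact (b), $G_n\to G^U$ locally uniformly. Applying (\ref{tail}) with $A$ large and then $\eta/\rho$ large, we see that $U_n\to U$ locally uniformly. So both theorems follow once $U$ is identified.

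\subsection{The $g$-function}
We use the $g$-functions of \cite{C}. If $\epsilon=1$ and $s_-<s<s_+$, let
\[
g(z)=\frac1{30}\int_{\beta_1}^z(\lambda-\alpha)\Pi(\lambda)^{1/2}d\lambda,\qquad E=(-\infty,\beta_3]\cup[\beta_2,\beta_1].
\]
Otherwise let $z_0$ be the smallest real root of (\ref{cubic}), let $v=z-z_0$, and put
\[
g(z)=v^{3/2}\Big(\frac{v^2}{105}+\frac{z_0v}{30}+\frac{z_0^2}{24}-\frac\epsilon3\Big),\qquad E=(-\infty,z_0].
\]
In both cases $g$ has the following properties.
\begin{itemize}
\item[(i)] As $z\to\infty$, $g(z)=\theta(z)+\bigO(z^{-1/2})$, where $\theta(z)=\frac1{105}z^{7/2}-\frac\epsilon3z^{3/2}+sz^{1/2}$.
\item[(ii)] On $E$ we have $\Re g=0$ and $\Im g'\geq0$. Hence $-\Re g$ is continuous and subharmonic in $\C$, and harmonic off $E$.
\item[(iii)] On $\R\setminus E$ we have $\Re g>0$, except that $g(\sqrt{15})=0$ when $\epsilon=1$ and $s=s_+$.
\end{itemize}
In the elliptic case, (i) follows from (\ref{mod1})--(\ref{mod2}), and the signs follow from (\ref{mod2}) and $\beta_3<\alpha<\beta_2$. In the algebraic case, (i) follows from (\ref{cubic}). The quadratics $v^{-3/2}g$ and $v^{-1/2}g'$ have discriminants $(80\epsilon-3z_0^2)/6300$ and $(48\epsilon-z_0^2)/720$. This settles (ii) and (iii) for $\epsilon=-1$, and also for $\epsilon=1$ and $s\leq s_-$, where $z_0\geq4\sqrt3$. For $\epsilon=1$ and $s\geq s_+$ we have $z_0\leq-\frac43\sqrt{15}$. Then the first discriminant is nonpositive, vanishing only at $s_+$, and all terms of the second quadratic are positive for $v<0$.

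\subsection{Convergence to the $g$-function}
Normalize $\psi_+$ by (\ref{norm}), with $R=\rho$ and $K$ large and fixed. With $v_K=2\cdot6^{1/3}K$, define the following analytic functions:
\[
V_K(z)=\frac1{16}\int_{-z}^{v_K}(z+v)^{1/2}v^2\,dv\quad(|z|<3K),\qquad h_n(z)=\frac1N\log\psi_+(x_n,t_n,\rho z)-V_K(z),
\]
the latter off the real axis. In Propositions \ref{prop:log} and \ref{prop:w}, substitute $x=\rho^3v^3/48$ and use (\ref{class}). This gives
\begin{equation}\label{wlim}
\frac1N\log\psi_+(0,0,\rho z)\to V_K-\frac{z^{7/2}}{105},\qquad\frac1N\log w(\rho z)\to-2V_K,\qquad\frac\rho N\frac{\dot w}w(\rho z)\to-2V_K' .
\end{equation}
The first limit is locally uniform for nonreal $|z|<K$. The second is uniform on $[-K,K]$, and the third is uniform for real $z$ with $1/K\leq|z|\leq K$.

The proof of the next proposition adapts the variational ideas of Lax and Levermore \cite{LL} and of the theory of weighted polynomials \cite{ST}.

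\begin{proposition}\label{prop:g}
We have $\Re h_n\to-\Re g$ in $L^1_{\rm loc}(\{|z|<K/2\})$. Moreover $G^U(0,\cdot)$ is analytic at every real point where $\Re g>0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:log} and fact (d), the subharmonic functions $\Re h_n$ are uniformly bounded above for $|z|<K/2$, and locally bounded off $\R$. Along a subsequence, the left hand side of (\ref{log1}) at $\zeta=\rho z$, divided by $N$, converges in $\C_+$. By (\ref{wlim}), for every $K$ the functions $\Re h_n$ then converge in $L^1_{\rm loc}$ to one and the same subharmonic function $S$. It is defined on all of $\C$ and harmonic off $\R$. By (\ref{log1}) and (i),
\begin{equation}\label{Sinf}
S=-\Re g+\bigO(\omega^4|z|^{-1/2}),\qquad|z|\geq1 .
\end{equation}
Recall from \cite[Sections 3.2 and 3.4]{H2} that $\limsup\Re h_n=S$ outside a polar set, and that $\limsup\sup_Q\Re h_n\leq\sup_QS$ for compact $Q$. Write $G_n=G_n(0,\cdot)$. By (\ref{jump}) and (\ref{wlim}),
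\begin{equation}\label{ImG}
|\Im G_n(\lambda)|=\rho^{1/2}w\psi_+^2=\exp\big(2N(\Re h_n(\lambda)+o(1))\big),
\end{equation}
uniformly on $[-K/2,K/2]$.

\emph{Step 1: $S\leq0$ on $\R$.} The left hand side of (\ref{ImG}) is bounded in $L^1_{\rm loc}$, because $G_n(i)$ is bounded. Along a further subsequence we therefore have $\limsup\Re h_n\leq0$, and so $S\leq0$, almost everywhere on $\R$. A subset of $\R$ of full measure is not thin at any real point. Hence $S\leq0$ on all of $\R$.

\emph{Step 2: near a real point $\lambda_0$ with $S(\lambda_0)<0$, $S$ is harmonic and $G^U(0,\cdot)$ is analytic.} By upper semicontinuity, there is a disk $D$ around $\lambda_0$ such that, in the variable $z$,
\begin{equation}\label{small}
\rho^{1/2}\sup_D|\psi_+|^2\,\sup_{D\cap\R}w\leq e^{-cN}.
\end{equation}
In particular the measure of $-G^U(0,\cdot)$ vanishes on $D\cap\R$. Suppose that, for infinitely many $n$, $\psi_+$ has two zeros $\lambda_1<\lambda_2$ in the concentric disk of half the radius. Then $G_n(\lambda_1)=G_n(\lambda_2)=0$, and the Herglotz representation gives
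\[
\int_\R\frac{|\Im G_n(\lambda)|}{(\lambda-\lambda_1)(\lambda-\lambda_2)}\,d\lambda=0 .
\]
The part over $D\cap\R$ tends to $0$, by (\ref{small}) and the maximum principle for $\psi_+^2/((z-\lambda_1)(z-\lambda_2))$. The remaining part is at least $c|\Im G_n(i)|-o(1)$, which stays positive. This is a contradiction. So $\Re h_n$ has Riesz mass at most $1/N$ near $\lambda_0$, and $S$ is harmonic there.

\emph{Step 3: $S=-\Re g$.} By Step 1 and (ii), the positive part of $S+\Re g$ is subharmonic in $\C$. By (\ref{Sinf}) and fact (d) it tends to $0$ at infinity, so it vanishes. By Steps 1 and 2, $S=0$ on the support of its Riesz measure. Hence $S$ is continuous, by the continuity principle for potentials \cite{ST}. Since $-\Re g\leq0$ on that support, the positive part of $-\Re g-S$ is also subharmonic, and vanishes for the same reason.
\end{proof}

\subsection{Proof of Theorems \ref{thm:alg} and \ref{thm:ell}}
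By Proposition \ref{prop:g}, $\frac\rho N\dot\psi_+/\psi_+\to V_K'-g'$ for nonreal $|z|<K/2$. Multiply (\ref{loop}) by $\rho^{3/2}/N$ and let $n\to\infty$. On $1/K<|\lambda|<K/2$ each term converges in the sense of distributions. For the first term this follows from Proposition \ref{prop:log} and fact (e). For the second it follows from (\ref{wlim}) and the weak convergence of the measures $\Im G_n\,d\lambda$. The right hand side tends to $0$.

The terms containing $V_K'$ cancel. As $K$ is arbitrary, the function
\[
H(z)=g'(z)\,G^U(0,z)
\]
has a real boundary value on $\R\setminus\{0\}$, and extends analytically to $\C\setminus\{0\}$ by reflection.

By fact (c), $H$ has at most a simple pole at $0$. Its residue is real, and equals $g'(0)$ times the mass at $0$ of the measure of $-G^U(0,\cdot)$. If $\Re g(0)>0$, that mass is zero by Proposition \ref{prop:g}. If $\Re g(0)=0$, then $\Re g'(0)=0$ because $\Re g\geq0$ on $\R$. Either way the residue vanishes, and $H$ is entire. Since $G^U\sim\frac12z^{-1/2}$ along the imaginary axis, facts (c) and (d) show that $H$ is a real polynomial of the form $z^2/60+\cdots$.

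Replacing $x_n$ by $x_n+\rho^{-1/2}X$ does not change $s$. So for every $X$ we have
\begin{equation}\label{final}
G^U(X,z)=\frac{H(X,z)}{g'(z)},\qquad H(X,z)=\frac{z^2}{60}+\cdots\ \mbox{ a real quadratic in }z .
\end{equation}

Suppose first that $\epsilon=1$ and $s_-<s<s_+$. Then $\Re g(\alpha)>0$, so $G^U$ has no pole at $\alpha$, and $H(X,\alpha)=0$. Hence $G^U=\frac12(z-\mu(X))\Pi^{-1/2}$, and $U$ is a translate of $W$ by Lemma \ref{lem:cn}.

In the remaining cases, $(z-z_0)^{1/2}G^U(X,z)$ is a real rational function which is regular at $z_0$ and equals $\frac12$ at infinity. It has no nonreal poles, and no poles where $\Re g>0$. It has none on $(-\infty,z_0)$ either, because the poles of $G^U$ are simple with real residues, while $(z-z_0)^{1/2}$ is imaginary there. Unless $\epsilon=1$ and $s=s_+$, property (iii) now gives $G^U=\frac12(z-z_0)^{-1/2}$, and $U=z_0/2$ by (\ref{ids}). This proves Theorem \ref{thm:alg}.

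If $\epsilon=1$ and $s=s_+$, then $z_0=\beta_3$, and a simple pole at $\sqrt{15}=\beta_1=\beta_2$ is possible. By Lemma \ref{lem:cn}, $U$ is a translate of $W$ or the constant $\beta_3/2$, which is a limit of such translates. Thus for all $s\in(s_-,s_+]$, every limit point of the precompact sequence $U_n$ lies in the closure of the set of translates of $W$. This proves Theorem \ref{thm:ell}. \qed

\section{Possible generalizations}\label{sec:gen}
We close with some questions that are not settled here.

\subsubsection*{Other flows}
Section \ref{sec:bdd} uses a real $2\times2$ Lax pair which is polynomial in $\zeta$ and transports the Weyl solutions, together with the behavior of $m_\pm$ at infinity. We expect a version of Theorem \ref{thm:refl} for the Toda lattice and the defocusing nonlinear Schr\"odinger equation. We do not know whether the bound on $u$ has to be uniform in time.

\subsubsection*{Other growth rates and the phase}
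For data of size $|x|^\nu$ with $0<\nu<1$, the $g$-function should be replaced by the solution of the corresponding obstacle problem. For cube root solutions, it remains to express the phases $X_n$ in terms of the weight $w$, and to characterize the weights that occur.

\end{document}
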